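\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremlet}{Theorem}
\renewcommand{\thetheoremlet}{\Alph{theoremlet}}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\id}{Id}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Ad}{Ad}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\title[Automatic continuity for diffeomorphism groups]{Automatic continuity of unitary representations \\ of diffeomorphism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
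For every smooth manifold $M$, we prove that each unitary representation of the abstract group $\Diff_c(M)$ on a separable Hilbert space is strongly continuous. The same holds for isometric actions on separable reflexive Banach spaces, on separable complete $\mathrm{CAT}(0)$ spaces, and on separable preduals of von Neumann algebras. These results follow from a continuity criterion for homomorphisms from $\Diff_c(M)$ to an arbitrary Polish group.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $M$ be a smooth manifold without boundary of dimension $n\geq 1$, and let $\Diff_c(M)$ be its group of compactly supported $C^\infty$ diffeomorphisms. For a compact set $K\subset M$, the diffeomorphisms that equal the identity outside $K$ form a subgroup $\Diff_K(M)$, which is a Polish group in the $C^\infty$ topology. We call a map defined on $\Diff_c(M)$ continuous if its restriction to every $\Diff_K(M)$ is continuous. For closed $M$, this is the usual notion.

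A topological group has the \emph{automatic continuity property} if every homomorphism from it to a separable topological group is continuous. Extending a method of Hodges, Hodkinson, Lascar, and Shelah \cite{HHLS}, Kechris and Rosendal \cite{KR} established this property for Polish groups with ample generics, such as the permutation group of $\mathbb{N}$. Ben Yaacov, Berenstein, and Melleray \cite{BBM} proved it for the automorphism group of a standard probability space, and Tsankov \cite{Tsankov} for the infinite-dimensional unitary group. Homeomorphism groups of manifolds were treated by Rosendal and Solecki \cite{RS} in dimension $1$, by Rosendal \cite{Rosendal} in dimension $2$, and by Mann \cite{Mann} in general.

\begin{theorem}[Mann, 2016]
The homeomorphism group of a compact manifold has the automatic continuity property.
\end{theorem}

To our knowledge, the corresponding question for $C^\infty$ diffeomorphism groups is open. The method used for homeomorphisms exploits that a disjoint union of small balls can be compressed into a set of very small volume by a homeomorphism close to the identity. A diffeomorphism close to the identity almost preserves volume, so this is impossible in the smooth category. Continuity is known when the target is itself a diffeomorphism group. Writing $\Diff_0$ for the identity component, we have the following theorem of Hurtado \cite{Hurtado}.

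\begin{theorem}[Hurtado, 2015]
If $M$ and $N$ are closed manifolds, then every homomorphism $\Diff_0(M)\to\Diff_0(N)$ is continuous.
\end{theorem}

This article concerns actions on infinite-dimensional spaces, and first of all unitary representations. These form a rich class. It includes the representations on configuration spaces studied by Vershik, Gel'fand, and Graev \cite{VGG} and, among projective representations, the positive energy representations of the diffeomorphism group of the circle \cite{GW}. In this theory, continuity is part of the definition. Our main result shows that it can be left out.

\begin{theoremlet}\label{thm:A}
Every unitary representation of the abstract group $\Diff_c(M)$ on a separable Hilbert space is strongly continuous. More generally, let $\Diff_c(M)$ act by isometries on a separable metric space $X$ which is
\begin{enumerate}[label=\textup{(\roman*)}]
\item a reflexive Banach space, or
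\item a complete $\mathrm{CAT}(0)$ space, or
\item the predual of a von Neumann algebra.
\end{enumerate}
Then the map $g\mapsto g\xi$ is continuous for every $\xi\in X$.
\end{theoremlet}

No measurability is assumed, and the actions in (i) and (iii) need not be linear. What these spaces have in common is that a group of isometries with a small orbit has a fixed point nearby. We show that this property suffices.

\begin{theoremlet}\label{thm:B}
Let $L$ be a Polish group acting continuously by isometries on a metric space $X$, and let $\xi\in X$. Suppose that for every $r>0$, there is a neighborhood $W$ of the identity in $L$ such that each subgroup of $L$ contained in $W$ fixes a point at distance at most $r$ from $\xi$. Then, for every homomorphism $\varphi:\Diff_c(M)\to L$, the map $g\mapsto\varphi(g)\xi$ is continuous.
\end{theoremlet}

This also settles the question for several further targets.

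\begin{corollary}\label{cor:targets}
Every homomorphism from $\Diff_c(M)$ to one of the following groups is continuous:
\begin{enumerate}[label=\textup{(\alph*)}]
\item the automorphism group of a von Neumann algebra with separable predual, with the topology of pointwise norm convergence on the predual;
\item the linear isometry group of a Banach space with separable dual, with the strong operator topology;
\item a Polish group in which some neighborhood of the identity contains no non-trivial subgroup.
\end{enumerate}
\end{corollary}

\begin{remark}
For the algebra of all bounded operators on a separable Hilbert space, part (a) says that projective unitary representations of $\Diff_c(M)$ are continuous. For $L^\infty[0,1]$, it says that every homomorphism to the group of non-singular transformations of $[0,1]$ is continuous.
\end{remark}

\begin{remark}
The regular representation on $\ell^2(\Diff_c(M))$ shows that separability is needed in Theorem \ref{thm:A}. The analogous statement for Lie groups is false. For instance, $\mathrm{SO}(3)$ acts faithfully on a countable set \cite{Kallman, Thomas}, and the resulting representation on $\ell^2(\mathbb{N})$ is discontinuous.
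\end{remark}

\begin{remark}
We do not prove the automatic continuity property for arbitrary separable targets. The main step, Proposition \ref{prop:small}, holds for every Polish target. The hypothesis of Theorem \ref{thm:B} is used only afterwards, to find a point fixed by the subgroup which that proposition provides.
\end{remark}

\section{Preliminaries and notation}

Manifolds are Hausdorff and second countable, and $[f,g]=fgf^{-1}g^{-1}$. A diffeomorphism is \emph{supported in} a closed set if it equals the identity outside that set. We abbreviate $G=\Diff_c(\R^n)$ and $G_K=\Diff_K(\R^n)$.

\subsection{Polish groups}

Throughout, $L$ is a Polish group. We fix a bounded, left-invariant, compatible metric on $L$ and write $\|s\|$ for the distance from $s$ to the identity. Thus $\|s^{-1}\|=\|s\|$ and $\|ss'\|\leq\|s\|+\|s'\|$. We use two standard facts about homomorphisms between Polish groups: a Borel homomorphism is continuous, and a continuous surjective homomorphism is open \cite[Section 1.2]{BK}.

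\begin{lemma}\label{lem:times}
For every homomorphism $\psi:\R\to L$, there are numbers $t_j>0$ with $t_j\to0$ and $\psi(t_j)\to1$.
\end{lemma}

\begin{proof}
The graph of $\psi$ is an uncountable subgroup of the second countable group $\R\times L$, so it is not discrete. This gives a sequence $t_j\neq0$ with the two limits, and we replace $t_j$ by $|t_j|$.
\end{proof}

For a homomorphism $\psi:H\to L$ from a Polish group $H$, the \emph{separating subgroup} is
\[
S(\psi)=\{s\in L \mid \psi(h_j)\to s \text{ for some sequence } h_j\to1 \text{ in } H\}.
\]

\begin{lemma}\label{lem:separating}
Let $L$ act continuously on a space $X$. If $\zeta\in X$ is fixed by $S(\psi)$, then $h\mapsto\psi(h)\zeta$ is continuous.
\end{lemma}

\begin{proof}
The closure $\overline H\subset H\times L$ of the graph of $\psi$ is a Polish group. The projection $\overline H\to H$ is continuous and surjective, hence open, and its kernel is $\{1\}\times S(\psi)$. The continuous map $(h,s)\mapsto s\zeta$ on $\overline H$ is constant on the fibers of this projection. It therefore descends to a continuous map on $H$.
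\end{proof}

\subsection{Boxes, cut-offs, and translations}

Points of $\R^n$ are written as $(x,y)\in\R\times\R^{n-1}$. A \emph{box} is a set $[a,b]\times D$ with $a<b$, where $D$ is a product of $n-1$ compact intervals of positive length. We write $\tau_t(x,y)=(x+t,y)$.

We will often construct new diffeomorphisms from an element $g\in G_K$ close to the identity. We say that they are \emph{small with $g$} if they converge to the identity in the $C^\infty$ topology when $g$ does, all other choices being fixed. For example, if $\chi$ is a smooth function, then
\[
g^\chi:=\id+\chi\cdot(g-\id)
\]
lies in $G_K$ and is small with $g$. Iterating this construction gives the usual \emph{fragmentation}: if the interiors of compact sets $K_1,\dots,K_m$ cover $K$, then every $g\in G_K$ close to the identity is a product $g_1\cdots g_m$ of elements $g_i\in G_{K\cap K_i}$ that are small with $g$. The same holds on any manifold.

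Let $K$ be a box contained in the interior of a box $K'$. A \emph{translation flow for $(K,K')$} is the flow $(T_t)_{t\in\R}$ of a vector field that is supported in $K'$ and equals $\partial_x$ near $K$. There is a neighborhood of $K$ on which $T_t=\tau_t$ for all small $t$. If $u$ is supported in this neighborhood, then $[u,T_t]=[u,\tau_t]$.

\subsection{Rolling up a diffeomorphism}\label{sec:rolling}

The constructions in this subsection go back to Mather \cite{Mather}. Fix a box $K=[a,b]\times D$ and a number $t>0$, and put $\tau=\tau_t$. For $g\in G_K$ close to the identity, let
\[
U_g=g\circ(\tau g\tau^{-1})\circ(\tau^2g\tau^{-2})\circ\cdots.
\]
On a half-space $\{x\leq c\}$, all factors beyond a fixed one act trivially. Hence $U_g$ is a well-defined smooth map, which on each such half-space agrees with a diffeomorphism that is small with $g$. It is the identity outside $[a,\infty)\times D$, and
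\begin{equation}\label{eq:U}
U_g=g\tau U_g\tau^{-1}.
\end{equation}

\begin{lemma}\label{lem:rolling}
Every $g\in G_K$ close to the identity can be written as $g=e\,[u,\tau]$, where $u$ is supported in $[a,b+2t]\times D$, $e$ is supported in $[b,b+3t]\times D$, and both are small with $g$.
\end{lemma}

\begin{proof}
Choose a smooth function $\chi(x)$ that equals $1$ for $x\leq b+t$ and $0$ for $x\geq b+2t$. Put $u=(U_g)^\chi$ and $e=g\tau u\tau^{-1}u^{-1}$, so that $g=e\,[u,\tau]$. By \eqref{eq:U}, the map $e$ is the identity on $\{x\leq b\}$. On $\{x\geq b+3t\}$, each of $g$, $u$, and $\tau u\tau^{-1}$ is the identity.
\end{proof}

Call a diffeomorphism \emph{horizontal} if it preserves the coordinate $y$. For horizontal $g\in G_K$ close to the identity, the \emph{Mather invariant} is
\[
\mu(g)=\cdots\circ(\tau^{-1}g\tau)\circ g\circ(\tau g\tau^{-1})\circ\cdots.
\]
Only boundedly many factors act on any given point. The map $\mu(g)$ commutes with $\tau$, is small with $g$, and agrees with $U_g$ on $\{x\geq b\}$. We view it as a smooth family of diffeomorphisms of the circle $\R/t\Z$, parametrized by $y$ and trivial for $y\notin D$. It has the following properties.
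\begin{enumerate}[label=(M\arabic*)]
\item If $g_1$ is supported in $\{x\geq c\}$ and $g_2$ in $\{x\leq c\}$, then $\mu(g_1g_2)=\mu(g_1)\mu(g_2)$.
\item If $h$ is horizontal, commutes with $\tau$, and is close to a power of $\tau$, then $\mu(hgh^{-1})=h\mu(g)h^{-1}$.
\item If $g$ is supported in a box of width less than $t$, then $\mu(g)$ is the periodic extension of $g$.
\item If $\mu(g)=\id$, then $U_g\in G_K$ and $g=[U_g,\tau]$.
\end{enumerate}
Property (M1) holds because $\tau^lg_1\tau^{-l}$ commutes with $\tau^kg_2\tau^{-k}$ for $k\leq l$. Properties (M2) and (M3) are clear from the formula, and (M4) follows from \eqref{eq:U}.

\subsection{Products of small commutators}

We need one analytic result, due to Herman \cite{Herman}; see \cite{HT, HRT} for this form of it. Let $R_\theta$ denote the rotation of the circle by $\theta$.

\begin{theorem}[Herman]\label{thm:Herman}
Let $\alpha$ be Diophantine. There are smooth maps $f\mapsto\theta(f)\in S^1$ and $f\mapsto k(f)\in\Diff_0(S^1)$, defined near the identity in $\Diff_0(S^1)$, such that $\theta(\id)=0$, $k(\id)=\id$, and
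\[
f=R_{\theta(f)}\circ[k(f),R_\alpha].
\]
\end{theorem}

Let $h_1,h_2\in\mathrm{PSL}_2(\R)\subset\Diff_0(S^1)$ be non-commuting elements close to the identity. The images of $1-\Ad h_1$ and $1-\Ad h_2$ are distinct planes in $\mathfrak{sl}_2(\R)$. Hence $(k_1,k_2)\mapsto[k_1,h_1][k_2,h_2]$ is a submersion at the identity of $\mathrm{PSL}_2(\R)^2$, and has a smooth local section. We apply this section to $R_{\theta(f)}$ and take $h_3=R_\alpha$ with $\alpha$ small. The conclusion is that there are $h_1,h_2,h_3$ arbitrarily close to the identity, and smooth maps $k_i$ with $k_i(\id)=\id$, such that
\begin{equation}\label{eq:circle}
f=[k_1(f),h_1]\,[k_2(f),h_2]\,[k_3(f),h_3]
\end{equation}
for all $f$ near the identity in $\Diff_0(S^1)$.

For $n\geq2$, statements like the next lemma are due to Haller, Rybicki, and Teichmann \cite{HT, HRT}. We include a proof that also covers $n=1$.

\begin{lemma}\label{lem:perfect}
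Let $K$ be a box contained in the interior of a box $K'$, and let $V$ be an open neighborhood of the identity in $G_{K'}$. Then every $g\in G_K$ sufficiently close to the identity is a product of $4n$ commutators of elements of $V$.
\end{lemma}

\begin{proof}
Let $g_{(i)}\in G_K$ be the map whose first $i$ components are those of $g$ and whose other components are those of the identity. Then $g$ is a product of the $n$ elements $g_{(i)}g_{(i-1)}^{-1}$. Each of these changes only one coordinate and is small with $g$. After permuting coordinates, it is therefore enough to write a horizontal $g$ as a product of four commutators.

Write $K=[a,b]\times D$. Let $\chi$ be a function supported in $K'$ and equal to $1$ near $K$, and let $(T_s)$ be the flow of $\chi\partial_x$. Choose $t>0$ so small that $T_t,T_{-3t}\in V$ and $\chi=1$ on $[a-5t,b+25t]\times D$. Choose $h_1,h_2,h_3$ as in \eqref{eq:circle} for the circle $\R/t\Z$, and regard them as horizontal diffeomorphisms of $\R^n$ commuting with $\tau=\tau_t$. We take them so close to the identity that they move points by less than $t/10$ and that
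\[
H_i:=h_i^\chi\circ T_{-3t}\in V .
\]

Now let $g$ be close to the identity. Applying \eqref{eq:circle} for each $y$, we obtain families $k_1,k_2,k_3$ with
\[
\mu(g)^{-1}=[k_1,h_1][k_2,h_2][k_3,h_3].
\]
Since the maps in \eqref{eq:circle} are smooth, these families are smooth in $y$ and small with $g$. They are trivial for $y\notin D$.

Let $p_3\in t\Z\cap[b,b+t)$, and put $p_2=p_3+6t$ and $p_1=p_3+12t$. The interiors of the intervals
\[
I_i'=[p_i+4.6\,t,\,p_i+5.4\,t],\qquad I_i''=[p_i+3.1\,t,\,p_i+3.9\,t]
\]
project to two arcs that cover $\R/t\Z$. Fragment $k_i=k_i'k_i''$ along these arcs, and lift the two factors to $I_i'\times D$ and $I_i''\times D$. By (M1) and (M3), the product $\tilde k_i$ of the lifts satisfies $\mu(\tilde k_i)=k_i$.

The element $H_i\tilde k_i^{-1}H_i^{-1}$ is the conjugate of $\tilde k_i^{-1}$ by $h_i\tau^{-3}$, and is supported in $[p_i,p_i+3t]\times D$. So $c_i=[\tilde k_i,H_i]$ is supported in $[p_i,p_i+6t]\times D$, and (M1) and (M2) give $\mu(c_i)=[k_i,h_i]$. By (M1) again, $g'=c_1c_2c_3g$ has trivial Mather invariant. Now (M4) gives $g'=[U_{g'},\tau]=[U_{g'},T_t]$, and thus
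\[
g=c_3^{-1}c_2^{-1}c_1^{-1}[U_{g'},T_t].
\]
The elements $\tilde k_i$ and $U_{g'}$ are small with $g$, so they lie in $V$ once $g$ is close enough to the identity.
\end{proof}

\section{Thin boxes and periodic subgroups}

In this section, $\varphi:G\to L$ is an arbitrary homomorphism to a Polish group. For a box $K$, the failure of continuity on $G_K$ is measured by
\[
\osc(K)=\limsup_{g\to\id,\; g\in G_K}\|\varphi(g)\|.
\]
We first show that this number is small when $K$ is thin. As in \cite{RS, Rosendal, Mann}, the proof combines commutators with infinite products of disjointly supported maps.

\begin{proposition}\label{prop:thin}
For every $c\in\R$ and every product of intervals $D$ as above,
\[
\lim_{\eta\to0}\osc\big([c-\eta,c+\eta]\times D\big)=0 .
\]
\end{proposition}

\begin{proof}
Let $K_1'',K_2'',\dots$ be pairwise disjoint boxes with bounded union, and let $K_j$ be a box in the interior of $K_j''$. We claim that $\osc(K_j)\to0$.

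Choose a box $K_j'$ that lies in the interior of $K_j''$ and contains $K_j$ in its interior. Take a translation flow for $(K_j',K_j'')$. By Lemma \ref{lem:times}, there are arbitrarily small $t_j>0$ for which its time-$t_j$ map $F_j$ satisfies $\|\varphi(F_j)\|<1/j$. We fix such a $t_j$, small enough that $F_j=\tau_{t_j}$ on the $3t_j$-neighborhood of $K_j'$.

By Lemma \ref{lem:rolling}, every $h\in G_{K_j'}$ close to the identity has the form $e\,[u,F_j]$, with $u\in G_{K_j''}$ small with $h$. The factor $e$ is supported in a box whose interior misses $K_j'$, so it commutes with $G_{K_j'}$. It follows that
\[
[f,h]=[f,[u,F_j]]\qquad\text{for all } f\in G_{K_j'} .
\]
Together with Lemma \ref{lem:perfect}, this shows that every $g_j\in G_{K_j}$ sufficiently close to the identity can be written as
\[
g_j=\prod_{i=1}^{4n}\,[f_{ij},[u_{ij},F_j]],
\]
with all $f_{ij}$ and $u_{ij}$ in any prescribed neighborhood of the identity in $G_{K_j''}$. We prescribe these neighborhoods so that the infinite products $f_i=\prod_jf_{ij}$ and $u_i=\prod_ju_{ij}$ converge to elements of $G$. We then choose the $g_j$ so that, in addition, $\|\varphi(g_j)\|\geq\osc(K_j)-1/j$. As the boxes $K_j''$ are disjoint, we have
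\[
\varphi(g_j)=\prod_{i=1}^{4n}\big[\varphi(f_i),[\varphi(u_i),\varphi(F_j)]\big].
\]
On the right-hand side, only $\varphi(F_j)$ depends on $j$, and it tends to $1$. Hence $\varphi(g_j)\to1$, which proves the claim.

Let $\omega(c)$ denote the limit in the statement, which exists by monotonicity. Suppose that $\omega>\varepsilon>0$ at infinitely many points of $[0,1]$. These points contain a strictly monotone sequence, and thin boxes around its terms contradict the claim. So $\omega$ vanishes outside a countable subset of $[0,1]$, and we may choose $c_0$ with $\omega(c_0)=0$. For arbitrary $c$, some $f\in G$ agrees with $\tau_{c-c_0}$ on $[c_0-1,c_0+1]\times D$. Since conjugation by $f$ and conjugation by $\varphi(f)$ are homeomorphisms, we get $\omega(c)=0$.
\end{proof}

Let $Q=(0,1)^n$, and view $\Diff_c(Q)$ as a subgroup of $G$. A \emph{pattern} $P$ consists of points $0=c_0<c_1<\dots<c_m=1$, called its \emph{walls}, and an equivalence relation on the intervals $(c_{i-1},c_i)$ under which equivalent intervals have equal length. The sets $(c_{i-1},c_i)\times(0,1)^{n-1}$ are the \emph{cells} of $P$. We put
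\[
N_\eta(P)=\bigcup_{i=0}^m\,[c_i-\eta,c_i+\eta]\times[0,1]^{n-1}.
\]
For small $\eta$ this union is disjoint, so Proposition \ref{prop:thin} gives
\begin{equation}\label{eq:walls}
\lim_{\eta\to0}\ \limsup_{g\to\id,\; g\in G_{N_\eta(P)}}\|\varphi(g)\|=0 .
\end{equation}

The \emph{periodic subgroup} $C(P)\subset\Diff_c(Q)$ consists of the diffeomorphisms that have compact support in the union of the cells, and whose restrictions to any two equivalent cells are conjugate by the translation between those cells. For $\delta>0$, let $C_\delta(P)\subset C(P)$ be the subgroup of elements supported at distance at least $\delta$ from the complement of the union of the cells. These are Polish groups, and they increase to $C(P)$ as $\delta\to0$. Therefore
\[
S(P):=\bigcup_{\delta>0}S\big(\varphi|_{C_\delta(P)}\big)
\]
is a subgroup of $L$. The next lemma says that, in an isometric action, every periodic subgroup detects all discontinuities of $\Diff_c(Q)$.

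\begin{lemma}\label{lem:detect}
Let $L$ act continuously by isometries on a metric space $(X,d)$, and let $P$ be a pattern. If $\zeta\in X$ is fixed by $S(P)$, then $g\mapsto\varphi(g)\zeta$ is continuous on $\Diff_c(Q)$.
\end{lemma}

\begin{proof}
Put $\ell(g)=d(\varphi(g)\zeta,\zeta)$. Since the action is isometric, $\ell$ is subadditive and $\ell(g^{-1})=\ell(g)$. It suffices to show that $\ell(g)\to0$ as $g\to\id$ in $G_K$, for each compact $K\subset Q$. By Lemma \ref{lem:separating}, this is true on each $C_\delta(P)$.

Suppose first that $K=[a,b]\times D$ is a box inside one cell, and let $\varepsilon>0$. Take a translation flow $(T_t)$ for $K$ and a slightly larger box in the same cell. By Lemma \ref{lem:times} and Proposition \ref{prop:thin}, we can fix $t>0$ with the following properties: $T_t=\tau_t$ on $[a,b+3t]\times D$, we have $\ell(T_t)<\varepsilon$, and $\ell(e)<\varepsilon$ for all $e$ that are supported in $[b,b+3t]\times D$ and close to the identity.

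For $g\in G_K$ close to the identity, write $g=e\,[u,T_t]$ as in Lemma \ref{lem:rolling}. Let $\tilde u\in C(P)$ be obtained by copying $u$ to all equivalent cells. As $T_t$ is supported in the original cell, we have $[u,T_t]=[\tilde u,T_t]$. Thus
\[
\ell(g)\leq\ell(e)+2\ell(T_t)+2\ell(\tilde u)\leq3\varepsilon+2\ell(\tilde u).
\]
The element $\tilde u$ lies in a fixed $C_\delta(P)$ and is small with $g$, so $\ell(\tilde u)\to0$. Since $\varepsilon$ was arbitrary, $\ell(g)\to0$ on $G_K$.

Now let $K\subset Q$ be any compact set, and let $\eta>0$. By fragmentation, an element $g\in G_K$ close to the identity is a product of one factor supported in $N_\eta(P)$ and finitely many factors supported in fixed boxes inside cells, all small with $g$. On the latter factors, $\ell$ tends to $0$ by the case just treated. We conclude by letting $\eta\to0$ and using \eqref{eq:walls}.
\end{proof}

Finally, we describe how periodic subgroups interact with translations. Given a pattern $P$ and $t>0$, define a finer pattern $P^t$ by cutting each interval $(c,c')$ of $P$ at those points $c+t,c+2t,\dots$ which it contains. Two intervals of $P^t$ are equivalent if they have the same length and lie in equivalent intervals of $P$. Then $C(P^t)\subset C(P)$.

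\begin{lemma}\label{lem:refine}
Let $P$ be a pattern and let $t>0$.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item If $4t<\delta$, then every $g\in C_\delta(P)$ close to the identity has the form $e\,[u,\tau_t]$, where $u\in C(P)$, $e$ is supported in $N_{4t}(P)$, and both are small with $g$.
\item If $w$ lies in the closure of $C(P^t)$ in $G_{\overline Q}$, then $[w,\tau_t]$ is supported in $N_{2t}(P)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The group $C_\delta(P)$ is trivial on cells of width at most $2\delta$. For every other interval $(c,c')$ of $P$, apply Lemma \ref{lem:rolling} to the box $[c+\delta,c'-4t]\times[\delta,1-\delta]^{n-1}$, making the same choices in equivalent cells. The resulting maps and their commutators with $\tau_t$ are supported inside the cell. Their products over all cells are the required $u$ and $e$.

(2) The condition is closed, so we may assume $w\in C(P^t)$. If a cell of $P^t$ and its left neighbor both have width $t$ and lie in the same cell of $P$, then $w$ and $\tau_tw\tau_t^{-1}$ preserve this cell and agree on it. So $[w,\tau_t]$ is the identity on its closure. These closures cover $\overline Q\setminus N_{2t}(P)$, and $[w,\tau_t]$ is the identity outside $\overline Q\cup\tau_t\overline Q$.
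\end{proof}

\section{Proofs of Theorem \ref{thm:A} and Theorem \ref{thm:B}}

Here is the idea of the proof of Theorem \ref{thm:B}. By Lemma \ref{lem:detect}, it is enough to find a conjugate of some $S(P)$ in any given neighborhood of the identity. Suppose there is none. By Lemma \ref{lem:times}, we can choose translations $F_j$ with $\varphi(F_j)\to1$. The first part of Lemma \ref{lem:refine} then gives elements $u_j$, as close to the identity as we like, such that $u_jF_ju_j^{-1}$ has large image in $L$. By the second part, all later $u_k$ can be made to commute with $F_j$, up to an error in thin boxes. The infinite product $u=u_1u_2\cdots$ is a single diffeomorphism for which $\varphi(uF_ju^{-1})$ stays away from $1$. This is impossible, because conjugation by $\varphi(u)$ is continuous. Products of successive conjugators, each commuting with the earlier data, are familiar from \cite{AK} in dynamics and from \cite{HHLS, KR} in the study of automatic continuity.

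\begin{proposition}\label{prop:small}
Let $\varphi:G\to L$ be a homomorphism to a Polish group, and let $\varepsilon>0$. Then there are a pattern $P$ and an element $v\in\Diff_c(Q)$ such that
\[
\|\varphi(v)\,s\,\varphi(v)^{-1}\|\leq\varepsilon\qquad\text{for all } s\in S(P).
\]
\end{proposition}

\begin{proof}
Assume the contrary. By the definition of $S(P)$, we then have, for every pattern $P$ and every $v\in\Diff_c(Q)$, some $\delta>0$ with
\begin{equation}\label{eq:bad}
\limsup_{g\to\id,\; g\in C_\delta(P)}\|\varphi(vgv^{-1})\|>\varepsilon .
\end{equation}
Let $B=[-1,2]^n$, and let $(T_t)$ be the flow of a compactly supported vector field equal to $\partial_x$ on $B$. For $0<t\leq1$ and $w\in G_{\overline Q}$, we have $[w,T_t]=[w,\tau_t]\in G_B$.

We construct patterns $P_j$, elements $u_j\in C(P_{j-1})$, maps $F_j=T_{t_j}$, and closed neighborhoods $W_j$ of the identity in $G_{\overline Q}$. Start with the pattern $P_0$ that has one cell. At step $j\geq1$, put $v_j=u_1\cdots u_{j-1}$ and
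\[
|g|_j=\|\varphi(v_jgv_j^{-1})\| .
\]
This is a symmetric, subadditive function on $G$. We make the following choices, in this order.

\begin{enumerate}[label=(\arabic*)]
\item Choose $\delta_j$ such that \eqref{eq:bad} holds for $P_{j-1}$ and $v_j$.

\item Apply \eqref{eq:walls} to the homomorphism $g\mapsto\varphi(v_jgv_j^{-1})$. This gives $\eta_j\in(0,1)$ and an open neighborhood $V_j$ of the identity in $G_B$ such that
\begin{equation}\label{eq:error}
|e|_j<\varepsilon/4\quad\text{for all } e\in V_j \text{ supported in } N_{\eta_j}(P_{j-1}).
\end{equation}

\item By Lemma \ref{lem:times}, choose $t_j>0$ with $4t_j<\min(\delta_j,\eta_j)$ such that $F_j=T_{t_j}$ satisfies $\|\varphi(F_j)\|<1/j$ and $|F_j|_j<\varepsilon/4$. Put $P_j=(P_{j-1})^{t_j}$.

\item Choose $g_j\in C_{\delta_j}(P_{j-1})$ close to the identity with $|g_j|_j>\varepsilon$, and write $g_j=e_j[u_j,F_j]$ as in Lemma \ref{lem:refine}(1). We take $g_j$ so close to the identity that $e_j\in V_j$ and
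\begin{equation}\label{eq:support}
u_j\big(N_{2t_j}(P_{j-1})\big)\subset N_{\eta_j}(P_{j-1}).
\end{equation}
We also require that $v_ju_j$ is within $2^{-j}$ of $v_j$ in a fixed complete metric on $G_{\overline Q}$, and that $u_{k+1}\cdots u_j$ lies in the interior of $W_k$ for all $1\leq k<j$. This is possible because $u_j$ is small with $g_j$, and because $u_{k+1}\cdots u_{j-1}$ lies in the interior of $W_k$ by induction.

\item Choose $W_j$ such that $u_j[w,F_j]u_j^{-1}\in V_j$ for all $w\in W_j$.
\end{enumerate}

Since $u_jF_ju_j^{-1}=e_j^{-1}g_jF_j$, these choices give
\begin{equation}\label{eq:large}
|u_jF_ju_j^{-1}|_j>\varepsilon-\varepsilon/4-\varepsilon/4=\varepsilon/2 .
\end{equation}
By (4), the product $u=u_1u_2\cdots$ converges in $G_{\overline Q}$, and each tail $w_j=u_{j+1}u_{j+2}\cdots$ lies in $W_j$. The groups $C(P_k)$ decrease, so $w_j$ also lies in the closure of $C(P_j)$. Consider
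\[
e_j'=u_j[w_j,F_j]u_j^{-1}.
\]
It belongs to $V_j$ by (5), and it is supported in $N_{\eta_j}(P_{j-1})$ by Lemma \ref{lem:refine}(2) and \eqref{eq:support}. Thus $|e_j'|_j<\varepsilon/4$ by \eqref{eq:error}. From $u=v_ju_jw_j$, we get
\[
uF_ju^{-1}=v_j\,\big(e_j'\cdot u_jF_ju_j^{-1}\big)\,v_j^{-1}.
\]
With \eqref{eq:large}, this shows that
\[
\|\varphi(u)\varphi(F_j)\varphi(u)^{-1}\|=|e_j'\cdot u_jF_ju_j^{-1}|_j>\varepsilon/4
\]
for every $j$. But $\varphi(F_j)\to1$ and $\varphi(u)$ does not depend on $j$, so the left-hand side tends to $0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Since the action is isometric, it suffices to prove continuity at the identity of each $\Diff_K(M)$. Every compact $K$ is covered by finitely many images of $Q$ under charts $\R^n\hookrightarrow M$. By fragmentation, we may therefore assume that $M=\R^n$ and prove continuity on $\Diff_c(Q)$.

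Let $Y\subset X$ be the set of points $\zeta$ for which $g\mapsto\varphi(g)\zeta$ is continuous on $\Diff_c(Q)$. This set is invariant under $\varphi(\Diff_c(Q))$. It is also closed, because the orbit maps of a convergent sequence of points converge uniformly.

Let $r>0$, and let $W$ be as in the hypothesis. By Proposition \ref{prop:small}, there are $v\in\Diff_c(Q)$ and a pattern $P$ such that the subgroup $\varphi(v)S(P)\varphi(v)^{-1}$ is contained in $W$. This subgroup fixes a point $\zeta$ with $d(\zeta,\xi)\leq r$. The point $\varphi(v)^{-1}\zeta$ is then fixed by $S(P)$, so it lies in $Y$ by Lemma \ref{lem:detect}. Hence $\zeta\in Y$. As $r$ was arbitrary and $Y$ is closed, we obtain $\xi\in Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
In each case $X$ is complete and separable. So $L=\Iso(X)$, with the topology of pointwise convergence, is a Polish group acting continuously on $X$. Given $\xi\in X$ and $r>0$, put
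\[
W=\{s\in L\mid d(s\xi,\xi)<r\}.
\]
Let $S\subset W$ be a subgroup. Its orbit $A=S\xi$ contains $\xi$ and lies in the closed ball of radius $r$ around $\xi$. By Theorem \ref{thm:B}, it is enough to find a fixed point of $S$ in this ball.

In case (i), the isometries are real affine by the Mazur--Ulam theorem, and the closed convex hull of $A$ is weakly compact. A group of affine isometries preserving a non-empty weakly compact convex set fixes one of its points, by the theorem of Ryll-Nardzewski \cite{RN}. This case includes unitary representations.

In case (ii), the function $\zeta\mapsto\sup_{a\in A}d(\zeta,a)$ has a unique minimizer \cite[Proposition II.2.7]{BH}, which is therefore fixed by $S$. In case (iii), the theorem of Bader, Gelander, and Monod \cite[Theorem A]{BGM} says that this function has a minimizer fixed by every isometry that preserves $A$. In both cases the minimum is at most $r$. Since $\xi\in A$, the minimizer lies within distance $r$ of $\xi$.
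\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:targets}]
Part (a) is Theorem \ref{thm:A}(iii) for the induced action on the predual. For part (c), apply Theorem \ref{thm:B} to the action of the group on itself by left multiplication, with a left-invariant metric and $\xi=1$.

For part (b), let $E$ be the Banach space and $L$ its group of linear isometries. The action by inverse adjoints defines a homomorphism $L\to\Iso(E^*)$ between Polish groups. It is Borel, since the norm of $E^*$ is a supremum over countably many vectors of $E$, and so it is continuous. As $E^*$ is separable, a group of weak$^*$ continuous linear isometries preserving a non-empty weak$^*$ compact convex subset of $E^*$ fixes one of its points \cite{NP}. Applied to the weak$^*$ closed convex hull of an orbit, this verifies the hypothesis of Theorem \ref{thm:B} at every $\xi\in E^*$. Consequently, any homomorphism $\varphi:\Diff_c(M)\to L$ has continuous matrix coefficients. The norm of $E$ is a supremum over countably many functionals, so $\varphi$ is Borel on each $\Diff_K(M)$, and therefore continuous.
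\end{proof}

\end{document}
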